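# Density of rational points on canonically polarised varieties over function fields is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth family of canonically polarised varieties such that, for every large prime $p$, no algorithm decides which of its members over $\mathbb F_p(t)$ have a dense, or a potentially dense, set of rational points. The members we use are neither uniruled nor dominated by constant varieties. Both problems are in fact $\Pi_2$-hard, so density cannot be characterised by the existence or non-existence of finite geometric data. In particular, the forms of the Bombieri–Lang conjecture in positive characteristic proposed by Rössler and by Gillet–Rössler are false. The proof encodes diophantine equations in the exponents of variable powers of Frobenius. Its main tool is an isotropy theorem for quadratic Artin–Schreier equations.

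## 1. Introduction

Let $p$ be a prime number and let $K=\mathbb F_p(t)$. Let $Z$ be a variety over $K$. We say that $Z$ is *potentially dense* if $Z(L)$ is Zariski dense for some finite extension $L|K$. We say that $Z$ is *dominated by a constant variety* if there is a dominant rational map $W_{\bar K}\dashrightarrow Z_{\bar K}$, where $W$ is a variety over $\bar{\mathbb F}_p$.

The Bombieri–Lang problem over $K$ asks which varieties of general type are potentially dense. Such a variety is known to be dominated by a constant variety if it is a curve (Samuel [Sa]), if it embeds in an abelian variety (Hrushovski [H]), or if it is smooth with ample cotangent bundle (Gillet–Rössler [GR]). Unirational varieties of general type, such as those of Shioda [Sh], are also dominated by constant varieties. For smooth $Z$, the results of [R] and [GR] strengthen the conclusion to isotriviality when $p$ is large. These articles propose two conjectures, which contain the following statement.

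**Conjecture 1.1.** *Let $Z$ be a smooth projective variety over $K$ with ample canonical bundle. Suppose that $Z(K)$ is Zariski dense.*

*(a)* ([GR, Conj. 1.1]) *$Z$ is dominated by a constant variety.*

*(b)* ([R, Conj. 1.9]) *If $p>\dim(Z)^2\int_Z{\rm c}_1(\Omega_Z)^{\dim(Z)}$, then $Z_{\bar K}$ has a model over a finite field.*

We shall show that both parts fail, and that potential density has no characterisation in terms of conditions of this kind.

Recall that a set of integers is $\Sigma_1$ if it is recursively enumerable. It is $\Pi_2$ if it has the form $\{a\mid\forall y\,\exists w\ R(a,y,w)\}$ with $R$ decidable, and it is $\Sigma_2$ if its complement is $\Pi_2$. There are $\Pi_2$ sets which are not $\Sigma_2$.

**Theorem 1.2.** *Let $\mathcal S\subseteq\mathbb N$ be a $\Pi_2$ set. There are a dense open subscheme $U\subseteq\mathbb A^3_{\mathbb Z}$, a smooth projective morphism $\mathcal Z\to U$ with geometrically connected fibres and relatively ample canonical bundle, and an integer $p_0$, with the following properties. For all primes $p\geqslant p_0$ and all integers $a\geqslant2$, the point $(t,t^p,t^{p^a})$ lies in $U(K)$, and the fibre $Z_{p,a}$ over this point satisfies:*

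*(a) if $a\in\mathcal S$, then $Z_{p,a}(K)$ is Zariski dense;*

*(b) if $a\notin\mathcal S$, then $Z_{p,a}$ is not potentially dense;*

*(c) $Z_{p,a}$ is not geometrically uniruled and is not dominated by a constant variety.*

The dimension and the canonical degree of $Z_{p,a}$ do not depend on $p$ or $a$. So the inequality in Conjecture 1.1 (b) holds for all large $p$, and any $a\geqslant 2$ in $\mathcal S$ gives a counterexample to both parts of the conjecture.

Equations for $Z_{p,a}$ can be computed from $a$. Choosing for $\mathcal S$ a set which is not $\Sigma_2$, we obtain the following result.

**Theorem 1.3.** *There are integers $d$ and $v$ such that the following holds for all large $p$. Consider the smooth projective varieties $Z$ over $K$ of dimension $d$, with ample canonical bundle of degree $v$, which are neither uniruled nor dominated by a constant variety. There is no $\Sigma_2$ property $(E)$ such that, for all these varieties,*
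$$Z(K)\text{ is dense}\ \Longrightarrow\ Z\text{ has }(E)\ \Longrightarrow\ Z\text{ is potentially dense}.$$
*In particular, neither density nor potential density is decidable for these varieties.*

**Remark 1.4.** Theorem 1.3 says more than undecidability. Being isotrivial, unirational, uniruled or dominated by a constant variety are $\Sigma_1$ properties, since each is witnessed by finitely many varieties and rational maps over $\bar K$. Every Boolean combination of such properties is $\Sigma_2$, whether or not it is decidable, and is therefore excluded as a criterion. On the other hand, the density of $Z(K)$ is by definition a $\Pi_2$ property. It is thus $\Pi_2$-complete.

**Remark 1.5.** Theorem 1.3 concerns necessary and sufficient criteria, and does not exclude weaker necessary conditions. For instance, all the $Z_{p,a}$ are covered by isotrivial curves. We have not tried to estimate $d$, $v$ or $p_0$.

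The closest earlier undecidability result is Pheidas's theorem [Ph2] that the existence of a $K$-point on a variety is undecidable. It gives no information on density, and it concerns one fixed field. We borrow two ideas from that subject. The first is the detection of Frobenius orbits by squares, which goes back to work on Büchi's problem (see [PPV] and [Pa]). The second is the definition of multiplication from addition and the relation "$n'/n$ is a power of $p$" (see [Ph1] and [PPV]). We prove the versions that we need. Frobenius orbits were used to study the failure of uniform bounds for rational points in [AV] and [CUV]. Partial Frobenius maps were used to study rational curves on product-quotient surfaces in [Ch].

The proof runs as follows. Finitely many double covers, independent of $p$, force a rational point to satisfy relations $u'=u^{p^n}$, $T=t^{p^n}$ with a common variable exponent $n$. This lets us impose linear equations on exponents. It also lets us impose Artin–Schreier equations $z^Q-z=f$ in which $Q$ is variable. The main step (Theorem 2.2) shows that certain quadratic equations of this type can be solved only if an associated system of hermitian forms has an isotropic vector. This gives a non-linear relation between exponents, which persists over every finite extension of $K$. We then arrange the encoding so that the solutions of a diophantine equation produce a Zariski dense set of points. Finally, we resolve singularities in characteristic $0$ and make the canonical bundle ample by passing to an isotrivial family of curves.

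Our construction leaves the following question open.

**Question 1.6.** Is potential density decidable for surfaces of general type over $K$?

Section 2 states four technical results. Section 3 contains lemmas on heights, and section 4 completes the proofs of the technical results. Theorem 1.2 is proved in section 5.

**Basic notational conventions.** Varieties are geometrically integral. On a perfect field of characteristic $p$, we write $F$ for the automorphism $x\mapsto x^p$. We count $0$ as a square.

## 2. Main results

Let $k$ be an algebraically closed field of characteristic $p\geqslant11$. Let $M$ be the function field of a smooth projective curve $B$ of genus $g$ over $k$, and let $P$ be the perfect closure of $M$.

The *height* $h(x)$ of $x\in P$ is the degree of its polar $\mathbb Q$-divisor on $B$. The *level* $\nu(x)$ is the largest $p^j$, with $j\in\mathbb Z$, such that $x\in M^{p^j}$. We put $\nu(x)=\infty$ for $x\in k$. Both $h$ and $\nu$ are multiplied by $p$ under $F$. We have
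$$h(x+y),\ h(xy),\ h(x/y)\leqslant h(x)+h(y),\qquad \nu(x+y)\geqslant\min(\nu(x),\nu(y)),$$
and the last inequality is an equality if $\nu(x)\ne\nu(y)$. If $x\notin k$, then
$$\ell(x):=h(x)/\nu(x)$$
is a positive integer, namely the degree of the separable function $x^{1/\nu(x)}$.

A *link* is a quadruple $(u,u';\lambda,T)$. Its *radicands* are the 32 elements
$$(u+\gamma\lambda-i)(u'+\gamma T-i),\qquad 1\leqslant\gamma\leqslant4,\quad1\leqslant i\leqslant8.$$
The link is *Frobenius* if $u'=F^nu$ and $T=F^n\lambda$ for some $n\in\mathbb Z$. The radicands of a Frobenius link are squares in any field containing its entries, because $p^{|n|}+1$ is even. There is a converse.

**Proposition 2.1.** *Let $(u,u';\lambda,T)$ be a link in $M$ whose radicands are squares in $M$. It is Frobenius in each of the following cases.*

*(a) $\lambda\notin k$, and $h(u)$ exceeds a constant depending only on $M$ and $\lambda$.*

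*(b) $\lambda\in k$, $g=0$, and at least one of $u,u',T$ is not in $k$.*

Now let $q=p^n$ with $n\geqslant1$. Put
$$Q=q^9,\qquad\sigma=F^{9n},\qquad\Lambda=\mathbb F_q[\sigma,\sigma^{-1}].$$
Then $\Lambda$ is a commutative ring of Laurent polynomials and $P$ is a $\Lambda$-module. Write $\alpha\mapsto\bar\alpha$ for the $\mathbb F_q$-linear involution of $\Lambda$ exchanging $\sigma$ and $\sigma^{-1}$. A matrix $H$ over $\Lambda$ is *hermitian* (resp. *skew-hermitian*) if $\bar H_{ij}=H_{ji}$ (resp. $\bar H_{ij}=-H_{ji}$) for all $i,j$.

**Theorem 2.2.** *Suppose that $q>\max(36,g)$. Let $\mathcal H$ be a set of $2\times2$ matrices over $\Lambda$, each hermitian or skew-hermitian. Suppose that there are $x_1,x_2\in P$, not both in $k$, such that*
$$\sum_{i,j}(H_{ij}x_i)^{q^s}\,x_j\in(\sigma-1)P\qquad\text{for all }H\in\mathcal H\text{ and }5\leqslant s\leqslant8.$$
*Then there is a non-zero $(\alpha_1,\alpha_2)\in\Lambda^2$ such that $\sum_{i,j}H_{ij}\alpha_i\bar\alpha_j=0$ for all $H\in\mathcal H$.*

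**Corollary 2.3.** *Let $t\in M\setminus k$. There is an $n_0=n_0(M,t)$ with the following property. Let $n\geqslant n_0$, $n'\geqslant1$, $x\in P$, and $e=F^bt$ with $b\in\mathbb Z$. Suppose that the nine elements*
$$F^{n'}e-e,$$
$$x^{q^s}x-(\sigma e+\sigma^{-1}e)^{q^s}(F^{n'}e+F^{-n'}e),\qquad x^{q^s}e-e^{q^s}x\qquad(5\leqslant s\leqslant8)$$
*lie in $(\sigma-1)P$. Then $n'=9p^rn$ for some $r\geqslant0$.*

The last result is arithmetical. A *system* consists of:

- unknowns $n_1,\dots,n_m$;
- finitely many equations $\sum c_in_i=c_0+c'a$, with integer coefficients, where $a$ is a parameter;
- finitely many ordered *pairs* $(n_i,n_j)$ of distinct unknowns.

Given $p$ and $a$, a *solution* is a tuple of positive integers satisfying the equations, such that for each pair we have $n_j=9p^rn_i$ for some $r\geqslant0$. The solution is *$\Delta$-spread* if all these $r$ are positive and the numbers $0,n_1,\dots,n_m$ are at mutual distance at least $\Delta$.

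**Proposition 2.4.** *Let $\mathcal S$ be a $\Pi_2$ set. There is a system with the following properties, for all primes $p\geqslant5$ and all $a\geqslant2$. If $a\in\mathcal S$, there are $\Delta$-spread solutions for every $\Delta$. If $a\notin\mathcal S$, then $n_1$ is bounded on the set of solutions.*

## 3. Heights and levels in positive characteristic

**Lemma 3.1.** *Let $v,w\in M$ be such that $(v-i)(w-i)$ is a square for $1\leqslant i\leqslant8$. If $v\notin k$ and $\ell(v)>4g$, then $w=F^nv$ for some $n\in\mathbb Z$.*

**Proof.** Replacing $v$ or $w$ by a $p$-th root lying in $M$ preserves the hypothesis. So we may assume that $v$ is separable and that $w$ is separable or constant. Exchanging them if necessary, we may also assume that $d:=h(v)\geqslant h(w)$. We have $d>4g$.

By the Riemann–Hurwitz formula, the ramification indices of $v$ which exceed $1$ add up to at most $2(2d+2g-2)<5d$. So any $j$ fibres of $v$ contain more than $(j-5)d$ unramified points.

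If $w$ is constant, then seven of the functions $v-i$ are squares and have no simple zero. This is a contradiction.

So $w$ is not constant. There are more than $3d$ points at which some $v-i$ has a simple zero. At such a point, $w-i$ has odd order. At most $d$ of these points are poles of $w$, and $v-w$ vanishes at the others. Since $h(v-w)\leqslant2d$, we get $v=w$. ∎

**Proof of Proposition 2.1.** In case (a), we have $\nu(u+\gamma\lambda)>\nu(\lambda)$ for at most one $\gamma$. So if $h(u)$ is large, there are three values of $\gamma$ for which $\ell(u+\gamma\lambda)>4g$ and the heights $h(u+\gamma\lambda)$ are within a factor $2$ of each other.

The same is true in case (b), provided that $u\notin k$. If $u\in k$, then some $u'+\gamma T$ is non-constant. Lemma 3.1 then shows that $u+\gamma\lambda$ is non-constant, which is absurd.

For these three values of $\gamma$, Lemma 3.1 gives $u'+\gamma T=(u+\gamma\lambda)^{q_\gamma}$ with $q_\gamma\in p^{\mathbb Z}$. Each of the three left-hand sides is an $\mathbb F_p$-linear combination of the other two, so its height is at most the sum of their heights. Since $p>4$, the largest of the $q_\gamma$ occurs twice. Solving the two corresponding equations for $u'$ and $T$ gives the result. ∎

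The $\Lambda$-module $P/k$ is torsion free, and $h,\nu,\ell$ are defined on its non-zero elements. If the highest and lowest powers of $\sigma$ in $\beta\in\Lambda\setminus\{0\}$ are $\sigma^i$ and $\sigma^j$, then
$$h(\beta\xi)=Q^ih(\xi),\qquad\nu(\beta\xi)=Q^j\nu(\xi).$$
The next lemma is modelled on the Dedekind–Weber construction of a basis adapted to two valuations.

**Lemma 3.2.** *Let $E\subseteq P/k$ be a free $\Lambda$-module of rank $1$ or $2$. It has a basis $(e_l)$ such that, for all $\beta_l\in\Lambda$,*
$$h\Big(\sum\beta_le_l\Big)\geqslant\tfrac13\max_l h(\beta_le_l),\qquad\nu\Big(\sum\beta_le_l\Big)=\min_l\nu(\beta_le_l).$$

**Proof.** We may assume that the rank is $2$. Choose a basis minimising $\ell(e_1)+\ell(e_2)$. If $\xi_1,\xi_2$ are multiples of $e_1,e_2$ by units of $\Lambda$, then $\xi_1+\xi_2$ can replace either basis vector. Hence
$$\ell(\xi_1+\xi_2)\geqslant\max(\ell(\xi_1),\ell(\xi_2)).\tag{1}$$

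Suppose that the first assertion fails, and let $N=\max h(\beta_le_l)$. Then both $h(\beta_le_l)$ exceed $2N/3$. Let $\xi_l$ be the term of highest degree in $\beta_le_l$. We have
$$h(\xi_1+\xi_2)<N/3+2N/Q<2N/3<h(\xi_l).$$
Since $\nu(\xi_1+\xi_2)\geqslant\min\nu(\xi_l)$, this contradicts (1).

Suppose that the second assertion fails, and let $\xi_l$ be the term of lowest degree in $\beta_le_l$. Then $\nu(\xi_1)=\nu(\xi_2)$ and $\nu(\xi_1+\xi_2)\geqslant p\,\nu(\xi_1)$. Since $h(\xi_1+\xi_2)\leqslant2\max h(\xi_l)$, this again contradicts (1). ∎

The following computation is the one used to decode Gabidulin codes [Ga].

**Lemma 3.3.** *Let $r\leqslant2$. Let $Y_1,\dots,Y_r\in P$, and let $\omega_1,\dots,\omega_r\in P$ be linearly independent over $\mathbb F_q$. Suppose that the elements $w_i=\sum_lY_l^{q^i}\omega_l$ have height at most $N$ for $0\leqslant i\leqslant3$. Then $h(Y_l)\leqslant N$ for all $l$.*

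**Proof.** We bound the height of every non-zero $Y$ in the $\mathbb F_q$-span $\mathcal Y$ of the $Y_l$. Choosing a basis of $\mathcal Y$ and regrouping terms, we may assume that the $Y_l$ are also independent. If $r=1$, then $Y^{q-1}=w_1/w_0$ and we are done.

If $r=2$, write $\prod_{Y\in\mathcal Y}(X-Y)=X^{q^2}+c_1X^q+c_0X$. Then
$$w_{i+2}^{1/q^i}+c_1w_{i+1}^{1/q^i}+c_0w_i^{1/q^i}=0\qquad(i=0,1).$$
The matrix $(w_{i+j}^{1/q^i})_{0\leqslant i,j\leqslant1}$ is the product of the Moore matrices $(\omega_l^{1/q^i})$ and $(Y_l^{q^j})$, so it is invertible. Cramer's rule gives $h(c_0),h(c_1)\leqslant8N$. From $Y^{q^2-1}=-c_1Y^{q-1}-c_0$ we get $(q^2-q)h(Y)\leqslant16N$. ∎

## 4. Proof of Theorem 2.2, Corollary 2.3 and Proposition 2.4

**Proof of Theorem 2.2.** Let $E\subseteq P/k$ be the $\Lambda$-module generated by $x_1,x_2$, and let $\tilde E\subseteq P$ be its inverse image. Since $\Lambda$ is principal, $E$ is free. Choose a basis $(e_l)$ as in Lemma 3.2, numbered so that $\ell(e_1)$ is maximal, and lift it to $P$. Write
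$$x_i\equiv\sum_l\alpha_{il}e_l\pmod k.$$
The vector $(\alpha_{11},\alpha_{21})$ is non-zero, because the $x_i$ generate $E$. We claim that it has the required property. Suppose on the contrary that
$$\sum_{i,j}H_{ij}\alpha_{i1}\bar\alpha_{j1}\ne0\tag{2}$$
for some $H\in\mathcal H$.

*Step 1: an extremal term.* Let $\mu_s:P\otimes_{\mathbb F_q}P\to P$ be the map $x\otimes y\mapsto x^{q^s}y$. Put
$$\Theta=\sum_{i,j} H_{ij}x_i\otimes x_j\in\tilde E\otimes_{\mathbb F_q}\tilde E.$$
By hypothesis, $\mu_s(\Theta)\in(\sigma-1)P$ for $5\leqslant s\leqslant8$. This remains true if we change $\Theta$ by an element of the image of $\sigma\otimes\sigma-1$, and we shall do so freely.

The set $\mathcal B=\{\sigma^je_l\}_{j\in\mathbb Z,\,l}$ is an $\mathbb F_q$-basis of a complement of $k$ in $\tilde E$. So we may write $\Theta$ as the sum of an element of $k\otimes k$ and of finitely many terms of the following two kinds:

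- *linear terms* $c\otimes b$ or $b\otimes c$, with $c\in k$ and $b\in\mathcal B$;
- *quadratic terms* $c\,b\otimes b'$, with $c\in\mathbb F_q^\times$, where the pairs $(b,b')\in\mathcal B^2$ lie in distinct orbits of $\sigma\times\sigma$.

Since $H$ is hermitian or skew-hermitian, the set of orbits which occur is stable under exchanging $b$ and $b'$.

Let $\kappa$ be the maximum of $h(b)/\nu(b')$ over the quadratic terms. By (2), the orbit of some $(\sigma^je_1,e_1)$ occurs, and by symmetry we may take $j\geqslant0$. Thus
$$\kappa\geqslant\ell(e_1)\geqslant\ell(b)\geqslant1\qquad\text{for all }b\in\mathcal B.$$
Define the level of a term as the smaller of the levels of its two factors. We conclude:

$(*)$ *each factor of a term has height at most $\kappa$ times the level of that term.*

Choose a quadratic term with pair $(b_0,b_0')$ attaining $\kappa$, and put $\nu_0=\nu(b_0')$. We have $\nu(b_0)\geqslant h(b_0)/\kappa=\nu_0$, so this term has level $\nu_0$.

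*Step 2: normalisation.* The levels of the elements of $\mathcal B$ lie in at most two cosets of $Q^{\mathbb Z}$, one of which contains $\nu_0$. Since $Q=q^9$, the interval $[q^{-8}\nu_0,\nu_0)$ contains at most one of these levels. So there is a $J\in\{1,q^4\}$ such that, with $\nu_1=\nu_0/J$, the interval $[q^{-4}\nu_1,\nu_1)$ contains none.

Replace $M$ by $M^{\nu_1}$. This does not change $P$, $g$ or $\kappa$, and it divides all heights and levels by $\nu_1$. We now have $\nu_0=J$, and no element of $\mathcal B$ has level in $[q^5,q^9)$.

Translate each term by a power of $\sigma\otimes\sigma$ so that its level lies in $[1,Q)$, hence in $[1,q^5)$. The term $(b_0,b_0')$ is not moved. All factors now lie in $M$, and by $(*)$ they have height at most $\kappa q^5$. For fixed $l$, the polar divisors of the $\sigma^je_l$ increase with $j$. So the poles of all the factors are bounded by a single divisor of degree at most $2\kappa q^5$. Therefore
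$$h(\mu_s(\Theta))\leqslant4\kappa q^{s+5}.$$

Write $\mu_s(\Theta)=z_s^Q-z_s$. Then $\nu(z_s)=\nu(\mu_s(\Theta))$, so $z_s\in M$. Moreover
$$h(z_s)=h(\mu_s(\Theta))/Q\leqslant4\kappa q^4\qquad(5\leqslant s\leqslant8).\tag{3}$$

*Step 3: a differential operator.* Let $\mathcal B_0$ be the set of $b\in\mathcal B$ with $1\leqslant\nu(b)\leqslant J$. It has at most two elements and contains $b_0'$. By Lemma 3.2, each non-zero $\xi$ in its $\mathbb F_q$-span has level at most $J$.

Let $\mathcal D$ be the sheaf of differential operators on $B$ of order at most $J$, in the sense of Grothendieck, which kill $1$. It has a filtration with quotients $T_B^{\otimes j}$, $1\leqslant j\leqslant J$. Let $A$ be an effective divisor of degree $4gJ$. Each $T_B^{\otimes j}(A)$ has degree at least $2g$, so it is globally generated and has no $H^1$. Hence $\mathcal D(A)$ is globally generated.

Each $\xi$ as above has a non-zero Hasse derivative of order $\nu(\xi)\leqslant J$. There are finitely many such $\xi$, and $k$ is infinite. So some $\partial\in H^0(B,\mathcal D(A))$ kills none of them. In other words, the elements $\partial b$, for $b\in\mathcal B_0$, are linearly independent over $\mathbb F_q$.

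*Step 4: the contradiction.* The operator $\partial$ has order less than $pJ$, which is a power of $p$. So it is $M^{pJ}$-linear, and it kills $M^{pJ}$. Since $q^5\geqslant pJ$, applying $\partial$ to the equation $\mu_s(\Theta)=z_s^Q-z_s$ gives
$$\sum_{b\in\mathcal B_0}Y_b^{q^s}\,\partial b=-\partial z_s\qquad(5\leqslant s\leqslant8),$$
where $Y_b\otimes b$ is the sum of the terms of $\Theta$ with right factor $b$.

By (3), we have
$$h(\partial z_s)\leqslant(J+1)h(z_s)+4gJ\leqslant12\kappa Jq^4.$$
Lemma 3.3, applied to the $Y_b^{q^5}$, gives $q^5h(Y_b)\leqslant12\kappa Jq^4$.

On the other hand, $b_0$ occurs in $Y_{b_0'}$ with a non-zero coefficient. So Lemma 3.2 gives $h(Y_{b_0'})\geqslant h(b_0)/3=\kappa J/3$. It follows that $q\leqslant36$, a contradiction. ∎

**Proof of Corollary 2.3.** Write $n'=9nc+j$ with $|j|\leqslant9n/2$. The condition on $F^{n'}e-e$ implies that $F^{|j|}t-t=\sigma w-w$ for some $w\in P$. If $j\neq0$, then $w\notin k$ and
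$$\nu(t)=\nu(w)\leqslant h(w)\leqslant p^{-9n/2}h(t).$$
This is impossible for large $n$. Thus $F^{n'}=\sigma^c$ with $c\geqslant1$.

Put $\theta=\sigma+\sigma^{-1}$ and $\theta_c=\sigma^c+\sigma^{-c}$. We have
$$(\theta e)^{q^s}(\theta_ce)\equiv(\theta\theta_ce)^{q^s}e\pmod{(\sigma-1)P}.$$
So for large $n$, Theorem 2.2 applies to $(x_1,x_2)=(x,e)$ and to the matrices
$$\begin{pmatrix}1&0\\0&-\theta\theta_c\end{pmatrix},\qquad\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
It gives $(\alpha_1,\alpha_2)\neq0$ with $\alpha_1\bar\alpha_1=\theta\theta_c\,\alpha_2\bar\alpha_2$ and $\alpha_1\bar\alpha_2=\alpha_2\bar\alpha_1$. Hence $\alpha_2\ne0$ and $\theta\theta_c=(\alpha_1/\alpha_2)^2$.

Therefore all the roots of $(X^2+1)(X^{2c}+1)$ have even multiplicity. Write $c=p^rc'$ with $p\nmid c'$. The polynomial $X^{2c}+1$ has $2c'$ distinct roots, each of odd multiplicity $p^r$. They must all be roots of $X^2+1$, so $c'=1$. ∎

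**Proof of Proposition 2.4.** We first allow two extensions of the notion of a system.

- We allow *integer variables*, which range over $\mathbb Z$ and are subject to no spreading condition.
- We allow *inequalities* $\phi>0$, where $\phi$ is an integral linear form. In a $\Delta$-spread solution, we require $\phi\geqslant\Delta$.

Both can be eliminated with new unknowns $n,n'$. An integer variable is replaced by $n-2n'$; to get spread solutions, take $n'$ very large. An inequality is replaced by $\phi=n+n'$; if $\phi$ is large enough compared with $\Delta$, then $n$ and $n'$ can be chosen far from $0$, from each other and from the other unknowns. So it suffices to construct a system in the extended sense.

*Multiplication by a power of $p$.* Given integer variables $b,y,y'$, introduce three pairs $(m_i,m_i')$ of new unknowns, and impose
$$m_2=2m_1+1,\qquad m_2'=2m_1'+9b,\qquad m_3=3m_1+y,\qquad m_3'=3m_1'+9y',$$
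$$m_1<m_i<4m_1,\qquad m_1'<m_i'<4m_1'\qquad(i=2,3).$$
In a solution, the ratios $m_i'/9m_i$ are powers of $p$, and they are within a factor $4$ of the first one. So they are equal. It follows that $b$ is a power of $p$ and that $y'=by$.

Conversely, suppose that $b=p^r$ with $r\geqslant1$ and that $y'=by$. Taking $m_1$ large and $m_i'=9bm_i$ gives a spread solution, far from any previously chosen values.

*Positivity.* For an integer variable $y$, we express $y\geqslant1$ by imposing $y'=by$ as above, together with the inequality $y'>0$. Here $b$ is a new variable, which we take large to get spread solutions.

*Products.* For positive integer variables, we express $y_3=y_1y_2$ as follows. We ask for powers $b,b',b''$ of $p$ and integers $v,w$ such that $b'=b^2$, $b-y_j\geqslant 1$ for $j=1,2,3$, and
$$b''-1=(b'-1)\big(y_1+(b'-1)v\big),\qquad(b''-1)y_2=(b'-1)\big(y_3+(b'-1)w\big).$$
These conditions involve only multiplications by $b,b',b''$. They imply that $y_1y_2\equiv y_3\pmod{b'-1}$. Both sides lie strictly between $0$ and $b'-1$, so they are equal. Conversely, if $y_3=y_1y_2$, we can take $b$ large and $b''=(b')^{y_1}$.

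*Conclusion.* Write $\mathcal S=\{a\mid\forall y\,\exists w\ R(a,y,w)\}$. The set of $(a,y_1)$ such that $\forall y\leqslant y_1\ \exists w\ R(a,y,w)$ is recursively enumerable. By the Davis–Putnam–Robinson–Matiyasevich theorem [Ma], it is the projection of the set of positive integer zeros of a polynomial $D(a,y_1,\dots,y_l)$ with integer coefficients. Thus $a\in\mathcal S$ if and only if $y_1$ is unbounded on the zeros with first coordinate $a$.

We break the equation $D=0$ into linear equations and products of positive variables, and encode these as above. Finally, we add the equation $n_1=y_1$. This system has the required properties. ∎

## 5. Proof of Theorem 1.2

Fix a system as in Proposition 2.4. Let $t,t_1,t_2$ be the coordinates on $\mathbb A^3_{\mathbb Z}$. They will be specialised to $t,t^p,t^{p^a}$.

### 5.1. The links

We define an affine space $\mathbb A^N$ and a finite set of links whose entries are polynomial functions on it. Some of the coordinates will be called *markers*. We write $u\xrightarrow{\lambda,T}u'$ for the link $(u,u';\lambda,T)$.

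**(I)** For each unknown $n_i$, take a marker $T_i$.

**(II)** Each equation of the system can be written as
$$\sum_{j=1}^l\varepsilon_j(n_{i_j}-\delta_j)=0,\qquad\varepsilon_j=\pm1,\quad\delta_j\in\{0,1,a\},$$
because $\delta=n_1-(n_1-\delta)$. Let $\lambda_j$ be $t$, $t_1$ or $t_2$, according as $\delta_j$ is $0$, $1$ or $a$. Take new markers $W_1,\dots,W_l$ and new coordinates $u_i$, $i\in\mathbb Z/3l\mathbb Z$. For $1\leqslant j\leqslant l$, take the links
$$u_{2j-2}\xrightarrow{t,W_j}u_{2j-1},\qquad u_{2j-1}\xrightarrow{\lambda_j,T_{i_j}}u_{2j},\qquad u_{2l+j}\xrightarrow{t,W_j}u_{2l+j-1},$$
reversing the middle arrow if $\varepsilon_j=-1$. These links form a closed polygon.

**(III)** For each pair $(n,n')$ of the system, with markers $T,T'$, take new coordinates
$$e_{-9},\dots,e_{17},\qquad e^+,\ e^-,\qquad x_0,\dots,x_8,$$
and declare $e_0$ to be a marker. Consider the nine polynomials
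$$f_0=e^+-e_0,\qquad f_{1,s}=x_sx_0-(e_{s+9}+e_{s-9})(e^++e^-),\qquad f_{2,s}=x_se_0-e_sx_0,$$
where $5\leqslant s\leqslant8$. For each of these polynomials $f$, take new coordinates $z_{f,0},\dots,z_{f,8}$. Take the following links, all labelled $t,T$:
$$e_{-9}\to\dots\to e_{17},\qquad x_0\to\dots\to x_8,\qquad z_{f,0}\to\dots\to z_{f,8}\to z_{f,0}+f.$$
Take also the two links $e^-\to e_0\to e^+$, labelled $t,T'$.

**(IV)** For each marker $T$ introduced in (I)–(III), take two new coordinates $u,u'$ and the link $u\xrightarrow{t,T}u'$.

In every link, the first entry is a coordinate and the last entry is a marker. Every coordinate is an entry of some link.

Specialise $(t_1,t_2)$ to $(t^p,t^{p^a})$. We call a point of $\mathbb A^N(\bar K)$ *Frobenius* if all the links are Frobenius at that point.

**Lemma 5.1.** *Suppose that $p\geqslant 11$ and $a\notin\mathcal S$. Let $L|K$ be a finite extension. The points of $\mathbb A^N(L)$ at which all the radicands are squares in $L$ are not Zariski dense.*

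**Proof.** We compute heights in $M=L\bar{\mathbb F}_p$. The field $L$ has only finitely many elements of bounded height. So it suffices to show that, for large $C$, there is no such point whose coordinates all have height greater than $C$.

By Proposition 2.1 (a), such a point is Frobenius. By (IV), every marker has the form $F^bt$. In particular $T_i=F^{n_i}t$, where the $n_i$ are as large as we wish if $C$ is large.

Going round a polygon of (II), we find that the non-constant element $u_0$ is fixed by $F^m$, where $m=\sum\varepsilon_j(n_{i_j}-\delta_j)$. Hence $m=0$.

In (III), the links give $f=(\sigma-1)z_{f,0}$ with $\sigma=F^{9n}$. They also identify the nine $f$ with the nine elements of Corollary 2.3, for $x=x_0$ and $e=e_0$. So $n'=9p^rn$.

Thus $(n_i)$ is a solution of the system. For large $C$, this contradicts the boundedness of $n_1$. ∎

### 5.2. Density of the Frobenius points

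We first solve the relations of (III) in a polynomial ring. Let $p\geqslant137$ and let $c=p^r$ with $r\geqslant1$. Let $\tau$ be the automorphism $E_i\mapsto E_{i+1}$ of $\mathbb F_p[E_i:i\in\mathbb Z]$, and put $\sigma=\tau^9$. Consider the Laurent polynomials
$$\theta(X)=X+X^{-1},\qquad\theta_c(X)=X^c+X^{-c}=\theta(X)^c,\qquad\alpha=\theta^{(c+1)/2}.$$
We have $\alpha(X^{-1})=\alpha(X)$ and $\alpha^2=\theta\theta_c$. Hence
$$\zeta_1=\frac{\alpha(X)\alpha(Y)-\theta(X)\theta_c(Y)}{XY-1},\qquad\zeta_2=\frac{\alpha(X)-\alpha(Y)}{XY-1}$$
are Laurent polynomials. For $\zeta=\sum\zeta_{lm}X^lY^m$, write $\zeta[i,i']=\sum\zeta_{lm}E_{i+9l}E_{i'+9m}$. Put
$$\begin{gathered}e_i=E_i,\qquad e^\pm=E_{\pm9c},\qquad x_i=\alpha(\sigma)E_i,\\ z_{f_0,i}=(1+\sigma+\dots+\sigma^{c-1})E_i,\qquad z_{f_{j,s},i}=\zeta_j[i+s,i].\end{gathered}\tag{4}$$
Applying $\sigma$ to $\zeta[i,i']$ multiplies $\zeta$ by $XY$. It follows that $u'=\tau u$ for every link $u\to u'$ of (III) labelled $t,T$, and that $u'=\tau^{9c}u$ for the two links labelled $t,T'$.

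**Lemma 5.2.** *The polynomials (4) are algebraically independent.*

**Proof.** We work over $k=\bar{\mathbb F}_p$, in the finitely many variables which occur. Sort the variables $E_i$ into nine classes according to $i$ modulo $9$.

Each linear form in (4) involves only one class. In the class of $E_i$, $0\leqslant i\leqslant8$, these forms are obtained from $E_i$ by applying some of the seven operators
$$\sigma^{-c},\quad\alpha(\sigma),\quad\sigma^{-1},\quad1,\quad\sigma,\quad1+\dots+\sigma^{c-1},\quad\sigma^c.$$
These have distinct top degrees. So the linear forms are independent, and there are at most $63$ of them.

There are $72$ quadratic forms. For each of the $36$ unordered pairs of distinct classes, exactly two of them are bilinear forms between these classes, and their matrices are the coefficient matrices of $\zeta_1$ and $\zeta_2$.

We claim that every non-trivial $k$-linear combination of $\zeta_1,\zeta_2$ has a coefficient matrix of rank at least $c-1$. The rational function $\alpha$ is separable of degree $c+1$. Let $X_0,\dots,X_c$ be the points of a general fibre. The matrix $(\zeta_2(X_i,X_j^{-1}))$ is diagonal, with non-zero entries $X_i\alpha'(X_i)$. So $\zeta_2$ has rank at least $c+1$. Next, we have
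$$\zeta_1=\alpha(Y)\zeta_2+\theta_c(Y)(X^{-1}-Y^{-1}).$$
The last term has rank at most $2$, and multiplication by a non-zero Laurent polynomial in $Y$ preserves the rank. The claim follows.

Thus the symmetric matrix of any non-trivial combination of the $72$ quadratic forms has rank at least $c-1$. The points at which its differential lies in the span of the linear forms make up a subspace of codimension at least $c-64$. The combinations are parametrised by $\mathbb P^{71}$, and $c-64>71$. So at a general point the differentials of all the polynomials (4) are independent. ∎

**Lemma 5.3.** *If $p\geqslant137$ and $a\in\mathcal S$, the Frobenius points of $\mathbb A^N(K)$ are Zariski dense.*

**Proof.** Let $G$ be a non-zero polynomial over $\mathbb F_p$ in $t$ and the coordinates. Choose $\Delta$ with $p^\Delta>2\deg G$. Choose a $(\Delta+a)$-spread solution $(n_i)$ and put $T_i=F^{n_i}t$. We call $b$ the *position* of $F^bt$. We assign the remaining coordinates block by block, each time using positions far beyond those already used.

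In a block (II), give $W_1,\dots,W_l$ rapidly increasing positions, and then give $u_0$ a much larger position. The links determine the other $u_i$, and the polygon closes up because the equation is satisfied. The positions of two distinct vertices differ either by some $\pm(n_{i_j}-\delta_j)$, or by an expression in which the position of some $W_j$ occurs. So they can be made at least $\Delta$ apart.

In a block (III), we have $n'=9cn$ with $c=p^r$ and $r\geqslant1$. Use (4), substituting $E_i=F^{b+in}t$ for the variables which occur, with $b$ large.

In a block (IV), give $u$ a large position, and let the link determine $u'$.

We obtain a Frobenius point of $\mathbb A^N(K)$ of the form $\Phi(F^{b_1}t,\dots,F^{b_m}t)$. Here $0,b_1,\dots,b_m$ are non-negative integers at mutual distance at least $\Delta$, and $\Phi$ is a polynomial map over $\mathbb F_p$ of degree at most $2$. By Lemma 5.2, $\Phi$ is dominant. So $G(t,\Phi)$ is a non-zero polynomial of degree less than $p^\Delta$. Our substitution sends its distinct monomials to distinct powers of $t$. Hence $G$ does not vanish at our point. ∎

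### 5.3. The family

Let $K_0=\mathbb Q(t,t_1,t_2)$. Among the radicands of all the links, choose $R_1,\dots,R_m$ whose classes form a basis of the group generated by all the radicands in $\bar K_0(\mathbb A^N)^\times$ modulo squares. Let $Y$ be the cover
$$y_j^2=R_j\qquad(1\leqslant j\leqslant m)$$
of the open subset of $\mathbb A^N_{K_0}$ where no radicand vanishes. It is a smooth variety. On $Y$, every radicand is the product of an element of $K_0^\times$ and the square of a unit. By Hironaka's theorem, $Y$ has a smooth projective compactification $\bar Y$.

To make the canonical bundle ample, we use an auxiliary surface. Let $\varphi(u)=u^9-1$. Blow up the $81$ points $\varphi(u)=\varphi(v)=0$ of $\mathbb P^1\times\mathbb P^1$. Let $S$ be the normalisation of the blow-up in the extension
$$w^3=\varphi(v)/\varphi(u).$$
The branch locus consists of the strict transforms of $18$ lines. These are disjoint, so $S$ is smooth.

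Let $f_1,f_2$ be the classes of the two rulings and let $\mathcal E$ be the exceptional divisor. The canonical class of $S$ is the pull-back of
$$(f_1+f_2)+\tfrac13(9f_1+9f_2-\mathcal E).$$
The class $9f_1+9f_2-\mathcal E$ is globally generated and relatively ample over $\mathbb P^1\times\mathbb P^1$. So $\omega_S$ is ample. Let $\psi:S\to\mathbb P^1$ be the map given by $u$.

Choose a very ample line bundle $\mathcal L$ on $\bar Y$ such that $\omega_{\bar Y}\otimes\mathcal L$ is ample. Let $Z\subseteq\bar Y\times S$ be the zero scheme of a general element of
$$H^0(\bar Y,\mathcal L)\otimes\psi^*H^0(\mathbb P^1,\mathcal O(1)).$$
By Bertini's theorem, $Z$ is smooth. By adjunction, $\omega_Z$ is ample.

The equation of $Z$ reads $\psi=\pi$, where $\pi$ is the rational function given by a general pencil on $\bar Y$. The general fibre of $Z\to\bar Y$ is the smooth projective curve of genus $7$ with equation
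$$w^3=\varphi(v)/\varphi(\pi).\tag{5}$$
The fibres are curves away from the base locus of the pencil, which has codimension $2$. So every geometric component of $Z$ dominates $\bar Y$, and $Z$ is geometrically integral.

All these objects and properties spread out over an open subscheme $U=\{G_0\ne0\}$ of $\mathbb A^3_{\mathbb Z}$, for some non-zero $G_0\in\mathbb Z[t,t_1,t_2]$. This defines $\mathcal Z\to U$. Choose $p_0\geqslant137$ larger than the degree of $G_0$ and the absolute values of its coefficients. Then $G_0(t,t^p,t^{p^a})\ne0$ in $K$ for all $p\geqslant p_0$ and $a\geqslant2$.

### 5.4. End of the proof

From now on, $Y$ and $Z=Z_{p,a}$ denote the fibres over $(t,t^p,t^{p^a})$. There is a finite extension $K'|K$ such that all the radicands are squares of units on $Y_{K'}$.

**Proof of (a).** By Lemma 5.3, the set $Y(K)$ is dense. So is the set of $y\in Y(K)$ such that $\pi(y)\in K\setminus\mathbb F_p$. The fibre (5) over such a $y$ has the infinitely many $K$-points
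$$v=\pi(y)^{p^{2j}},\qquad w=\varphi(\pi(y))^{(p^{2j}-1)/3}\qquad(j\geqslant0).$$
So the closure of $Z(K)$ contains all these fibres, and it is equal to $Z$.

**Proof of (b).** By Lemma 5.1, $Y(L)$ is not dense for any finite extension $L|K'$. Since $Z$ dominates $\bar Y$, it is not potentially dense.

**Proof of (c).** Let $\Omega\supseteq K'$ be an uncountable algebraically closed field. Consider a non-constant rational map $\mathbb P^1_\Omega\dashrightarrow Y_\Omega$. Some coordinate is non-constant along it. Apply Proposition 2.1 (b), with $k=\Omega$, to a link having this coordinate as an entry. We find that some marker is equal to $F^bt$ along the curve, for some $b\in\mathbb Z$.

So the rational curves of $Y_\Omega$ lie in a countable union of proper closed subsets, and $Y_\Omega$ is not uniruled. The general fibre of $Z\to\bar Y$ has genus $7$, so $Z_\Omega$ is not uniruled either.

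Suppose now that $Z$ is dominated by a constant variety. Then there are a variety $W$ over $k=\bar{\mathbb F}_p$ and a dominant rational map $W_{\bar K}\dashrightarrow Y_{\bar K}$. Take a link $(u,u';t,T)$ from (IV), and view $u,u',T$ as functions on $W_{\bar K}$.

Since $W(k)$ is dense in $W_{\bar K}$, there are two $k$-points in the domain of the map which are separated both by $u$ and by $T$. Let $\Gamma\subseteq W$ be an integral curve through them. It is defined over some finite field $\mathbb F_{q_1}$. Choose a finite extension $M$ of $K'k$ over which the map is defined and over which $\Gamma$ has a non-constant point. Let $\gamma_j\in\Gamma(M)$ be the image of this point under the $j$-th iterate of the $q_1$-Frobenius endomorphism of $\Gamma$.

The height of $\gamma_j$ is a positive constant times $q_1^j$. The functions $u$ and $T$ are non-constant on $\Gamma_M$. By the comparison of Weil heights on a curve, we get
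$$h(u(\gamma_j))\asymp q_1^j,\qquad h(T(\gamma_j))\asymp q_1^j,\qquad h(u'(\gamma_j))=O(q_1^j).$$
By Proposition 2.1 (a), the link is Frobenius at $\gamma_j$ for large $j$. Therefore
$$h(u'(\gamma_j))\,h(t)=h(u(\gamma_j))\,h(T(\gamma_j))\asymp q_1^{2j}.$$
This is a contradiction, and Theorem 1.2 is proved. ∎

## References

[AV] D. Abramovich and J. F. Voloch, *Lang's conjectures, fibered powers, and uniformity*, New York J. Math. 2 (1996), 20–34.

[Ch] B. Church, *Obstructions to unirationality for product-quotient surfaces over $\bar{\mathbb F}_p$*, arXiv:2508.14876.

[CUV] R. Conceição, D. Ulmer and J. F. Voloch, *Unboundedness of the number of rational points on curves over function fields*, New York J. Math. 18 (2012).

[Ga] E. M. Gabidulin, *Theory of codes with maximum rank distance*, Problems Inform. Transmission 21 (1985).

[GR] H. Gillet and D. Rössler, *Rational points of varieties with ample cotangent bundle over function fields*, arXiv:1312.6008.

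[H] E. Hrushovski, *The Mordell–Lang conjecture for function fields*, J. Amer. Math. Soc. 9 (1996), 667–690.

[Ma] Yu. Matiyasevich, *Hilbert's Tenth Problem*, MIT Press, 1993.

[Pa] H. Pasten, *Definability of Frobenius orbits and a result on rational distance sets*, Monatsh. Math. 182 (2017).

[PPV] H. Pasten, T. Pheidas and X. Vidaux, *Uniform existential interpretation of arithmetic in rings of functions of positive characteristic*, Invent. Math. 196 (2014).

[Ph1] T. Pheidas, *An undecidability result for power series rings of positive characteristic*, Proc. Amer. Math. Soc. 99 (1987).

[Ph2] T. Pheidas, *Hilbert's tenth problem for fields of rational functions over finite fields*, Invent. Math. 103 (1991).

[R] D. Rössler, *Strongly semistable sheaves and the Mordell–Lang conjecture over function fields*, arXiv preprint, 2014.

[Sa] P. Samuel, *Compléments à un article de Hans Grauert sur la conjecture de Mordell*, Publ. Math. IHÉS 29 (1966).

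[Sh] T. Shioda, *An example of unirational surfaces in characteristic $p$*, Math. Ann. 211 (1974), 233–236.
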